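\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
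\newcommand{\Gc}{\mathcal{G}}
\newcommand{\nb}{\mathbf{n}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}

\title[Domains with finite volume quotients]{Rigidity of domains with finite volume quotients in real Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $p,q>1$. We show that if a bounded convex domain in an affine chart of the Grassmannian of $p$-planes in $\Rb^{p+q}$ has a quotient of finite volume, then it is projectively isomorphic to the symmetric domain of $\SO(p,q)$. Convexity can be weakened to completeness of the intrinsic metric, and finite volume to sublinear volume growth. When $p=q=2$ this growth condition is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

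By a \emph{domain} in the Grassmannian $\Gr_p(\Rb^{p+q})$ we mean a non-empty connected open set $\Omega$. It is \emph{bounded} if it is relatively compact in some affine chart. Its \emph{automorphism group} $\Aut(\Omega)$ is its stabilizer in $\PGL_{p+q}(\Rb)$.

The basic example is the set $\Bc_{p,q}$ of $p$-planes on which a quadratic form of signature $(p,q)$ is positive definite. In a suitable chart this is the unit ball for the operator norm in the space $M_{q,p}(\Rb)$ of $q$-by-$p$ matrices. Its automorphism group is $\PO(p,q)$, and it is a model of the symmetric space of that group. So it has compact quotients, and also non-compact quotients of finite volume.

In real projective space, which is the case $p=1$, there are many non-symmetric convex domains with compact quotients (see~\cite{B2008}), and many with non-compact quotients of finite volume (see~\cite{M2012, CLT2015}). Van Limbeek and Zimmer discovered that other Grassmannians can be rigid.

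\begin{theorem}\cite{vLZ}\label{thm:vLZ}
If $p>1$, then every bounded convex domain in an affine chart of $\Gr_p(\Rb^{2p})$ on which a discrete group of automorphisms acts cocompactly is projectively isomorphic to $\Bc_{p,p}$.
\end{theorem}

They conjectured the corresponding statement for all $p,q>1$. The closest later results are the following.
\begin{enumerate}
\item Zimmer~\cite{Z2018} proved that a bounded domain with cocompact automorphism group is \emph{dually convex}. This means that for each $y\in\partial\Omega$ some $q$-plane is transverse to every point of $\Omega$ but not to $y$.
\item Chalumeau and Galiay~\cite{CG} proved rigidity for bounded domains in the Einstein universes of indefinite signature, one of which is $\Gr_2(\Rb^4)$. Galiay~\cite{G2024} did the same in the Shilov boundaries of Hermitian symmetric spaces of tube type. Both papers assume that the domain is \emph{almost-homogeneous}, that is, every boundary point is a limit point of an orbit.
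\item Galiay~\cite{G2026} studied the intrinsic metric in a larger class of flag manifolds and obtained restrictions on the boundary of an almost-homogeneous domain. That paper records the conjecture for real Grassmannians as open.
\end{enumerate}

All of these rigidity results start from an assumption which says where the orbits accumulate. Finiteness of the volume of a quotient gives no such information in advance. This leads to the question studied here.

\begin{question}
When $p,q>1$, can a non-symmetric bounded convex domain in $\Gr_p(\Rb^{p+q})$ have a quotient of finite volume?
\end{question}

We measure volume with the metric $K_\Omega$ introduced in~\cite{vLZ}, which generalizes the Hilbert metric. Suppose $\Omega$ is a bounded domain in the chart $M_{q,p}(\Rb)$. Given $X\in\Omega$ and a matrix $\nu$ of rank one, let $(-s_-,s_+)$ be the component of $0$ in $\{s: X+s\nu\in\Omega\}$ and set
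\begin{align*}
F_\Omega(X;\nu)=\frac{1}{s_+}+\frac{1}{s_-}.
\end{align*}
The distance $K_\Omega(X,X')$ is the infimum of the $F_\Omega$-lengths of the chains of rank one segments joining $X$ to $X'$ in $\Omega$. The associated Holmes--Thompson volume is, up to a constant,
\begin{align*}
d\Vol=\Leb(W_X)\,dX,\qquad W_X=\{\eta\in T^*_X\Omega:\abs{\eta(\nu)}\le F_\Omega(X;\nu)\text{ for all $\nu$ of rank one}\}.
\end{align*}
Both $K_\Omega$ and $\Vol$ are independent of the chart and invariant under $\Aut(\Omega)$. By John's theorem, using the Busemann volume instead would change $\Vol$ only by a bounded factor. For a discrete group $\Gamma\le\Aut(\Omega)$, let $V_\Gamma(r)$ be the volume of the image in $\Gamma\backslash\Omega$ of the $K_\Omega$-ball of radius $r$ about a fixed base point. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Suppose $p,q>1$, $\Omega\subset\Gr_p(\Rb^{p+q})$ is a bounded domain, and $K_\Omega$ is complete. If some discrete group $\Gamma\le\Aut(\Omega)$ satisfies
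\begin{align}\label{eq:growth}
\liminf_{r\to\infty}\frac{V_\Gamma(r)}{r}=0,
\end{align}
then $\Omega$ is projectively isomorphic to $\Bc_{p,q}$.
\end{theorem}

Completeness holds automatically if $\Omega$ is convex, if it is dually convex, or if $\Gamma$ acts cocompactly (Lemma~\ref{lem:complete}). So Theorem~\ref{thm:main} contains Theorem~\ref{thm:vLZ}, and it answers the question above.

\begin{corollary}\label{cor:main}
Suppose $p,q>1$ and $\Omega\subset\Gr_p(\Rb^{p+q})$ is a bounded domain which is either convex in an affine chart where it is bounded, or dually convex. If $\Gamma\le\Aut(\Omega)$ is discrete and $\Gamma\backslash\Omega$ has finite volume, then $\Omega$ is projectively isomorphic to $\Bc_{p,q}$ and $\Gamma$ is conjugate to a lattice in $\PO(p,q)$.
\end{corollary}

\begin{remark}
In Theorem~\ref{thm:main} the growth condition cannot be relaxed to $V_\Gamma(r)=O(r)$. The totally positive part of $\Gr_2(\Rb^4)$ is a non-symmetric, bounded, dually convex domain, and it has a quotient of linear volume growth (Section~\ref{sec:example}). We do not know the optimal growth condition when $p+q>4$.
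\end{remark}

\begin{remark}
Completeness cannot be dropped. Remove from $\Bc_{p,q}$ one orbit of a lattice. The rank one matrices form a set of dimension $p+q-1<pq$, so for almost every $X$ no rank one line through $X$ meets this orbit. Hence the quotient still has finite volume.
\end{remark}

\begin{remark}
Our proof uses boundedness in an essential way. We do not know whether Corollary~\ref{cor:main} extends to unbounded convex domains containing no rank one affine line. We also do not treat complex or quaternionic Grassmannians.
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{thm:main}} There are three steps, and none of them uses Theorem~\ref{thm:vLZ}. \newline

\noindent\textbf{Step 1: The domain is reflexive.} Let $\Omega^*$ be the set of $q$-planes transverse to every point of $\overline\Omega$. We call $\Omega$ \emph{reflexive} if it is a connected component of $\Omega^{**}$. The group $\Gamma$ acts properly on the component of $\Omega^{**}$ containing $\Omega$, and a boundary point of $\Omega$ inside it would force linear volume growth (Proposition~\ref{prop:reflexive}). Dual sets in flag manifolds come from~\cite{Z2018}, and the comparison with an invariant hull is adapted from~\cite{CG}. \newline

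\noindent\textbf{Step 2: Finding a recurrent ray.} A reflexive domain has a second order expansion at almost every endpoint of a rank one ray. We call such endpoints \emph{regular}.

\begin{theorem}[Theorem~\ref{thm:recurrence} below]
If $\Omega$ is reflexive and~\eqref{eq:growth} holds, then some rank one ray ends at a regular point and returns infinitely often to a compact subset of $\Gamma\backslash\Omega$.
\end{theorem}

This is the main step. The pairs consisting of a $p$-plane and a transverse $q$-plane form a symplectic manifold, and $\Omega\times\partial\Omega^*$ is a hypersurface in it. The conormals of $\partial\Omega^*$ have rank one, as for the coisotropic hypersurfaces of~\cite{GKZ}, so the characteristics of this hypersurface project to rank one lines. We obtain a flow with an invariant measure. For $p=1$ this is the familiar picture in Funk and Hilbert geometry (see~\cite{F2024}).

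The difficulty is that $\Omega^*$ need not be convex, so the volume gives no evident bound on this measure. We bound it on an exhausting family of subsets, and show that every orbit stays in one of them. \newline

\noindent\textbf{Step 3: Rescaling.} One such ray determines the domain.

\begin{theorem}[Theorem~\ref{thm:rescaling} below]
Suppose $p,q>1$ and $\Omega$ is reflexive. If a rank one ray ends at a regular point and is recurrent modulo $\Aut(\Omega)$, then $\Omega$ is projectively isomorphic to $\Bc_{p,q}$.
\end{theorem}

Rescaling at a point of second order differentiability is a classical way to recognize ellipsoids~\cite{B1960, SM2002}, and a different rescaling is central to~\cite{vLZ}. For ellipsoids one has to assume that the curvature at the point does not vanish. Here non-degeneracy is forced by the tensor product structure of the tangent spaces, and this is where $p,q>1$ is needed.

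\section{Preliminaries}

\subsection{Notations} Let $n=p+q$, $d=pq$, and $G=\PGL_n(\Rb)$. We write $\abs{\cdot}$ for the Euclidean norm of a vector or matrix, and $u\otimes v$ for $uv^\T$. The pairing $\ip{\eta,\nu}=\tr(\eta\nu)$ makes $M_{p,q}(\Rb)$ and $M_{q,p}(\Rb)$ dual to each other. Hausdorff measure of dimension $d-1$ is denoted by $dA$. We write $f\asymp g$ when $f/g$ lies between two positive constants.

We use the theorems of Rademacher and Alexandrov and the area formula, for which see~\cite{EG}. Alexandrov's theorem says that a convex function has a second order Taylor expansion at almost every point. It applies equally to locally semiconvex functions.

We also need an elementary inequality. Let $W\subset\Rb^d$ be a symmetric convex body, let $R\in W$ be non-zero, and let $\pi_R$ be the orthogonal projection along $R$. Then
\begin{align}\label{eq:cone}
\abs{R}\,\Leb_{d-1}(\pi_R W)\le \tfrac{d}{2}\Leb(W).
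\end{align}
Indeed, the Steiner symmetrization of $W$ along $R$ contains the double cone with base $\pi_RW$ and vertices $\pm R$.

\subsection{Affine charts} We identify $X\in M_{q,p}(\Rb)$ with the $p$-plane $\{(u,Xu)\}$, and $Y\in M_{p,q}(\Rb)$ with the $q$-plane $\{(Yv,v)\}$. The first chart consists of the $p$-planes transverse to the $q$-plane $\xi_0$ given by $Y=0$. The second consists of the $q$-planes transverse to $X=0$.

The closures of the rank one lines $X+\Rb\nu$ are pencils of $p$-planes. The group $G$ permutes these pencils and acts projectively on them, and the differential of any of its elements has the form $\nu\mapsto A\nu B$.

The planes $X$ and $Y$ are transverse exactly when
\begin{align*}
\Delta(X,Y):=\det(I-YX)=\det(I-XY)
\end{align*}
is non-zero. In that case we define
\begin{align*}
X_Y=X(I-YX)^{-1},\qquad Y_X=(I-YX)^{-1}Y.
\end{align*}
For fixed $Y$ the map $X\mapsto X_Y$ is a projective transformation, and so is $Y\mapsto Y_X$ for fixed $X$. Their differentials are
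\begin{align}\label{eq:differentials}
\dot X\mapsto (I-XY)^{-1}\dot X(I-YX)^{-1},\qquad \dot Y\mapsto (I-YX)^{-1}\dot Y(I-XY)^{-1},
\end{align}
and both have Jacobian $\Delta(X,Y)^{-n}$. If $\nu$ and $R$ have rank one, then
\begin{align}\label{eq:affine}
\begin{split}
\Delta(X+s\nu,Y)&=\Delta(X,Y)\big(1-s\ip{Y_X,\nu}\big),\\
\Delta(X,Y+sR)&=\Delta(X,Y)\big(1-s\ip{R,X_Y}\big).
\end{split}
\end{align}
In particular $\Delta$ is affine along rank one lines in each variable, and $Y_X=-d_X\log\abs{\Delta}$.

\begin{lemma}\label{lem:compact}
Suppose $g_k\in G$, and that $(x_k,\xi_k)$ and $(g_kx_k,g_k\xi_k)$ stay in a compact set of transverse pairs in $\Gr_p(\Rb^n)\times\Gr_q(\Rb^n)$. Suppose also that $\abs{dg_k(\nu)}\asymp\abs{\nu}$ for rank one vectors $\nu$ at $x_k$, uniformly in $k$. Then $\{g_k\}$ is relatively compact in $G$.
\end{lemma}

\begin{proof}
The group $G$ is transitive on transverse pairs. So after multiplying $g_k$ on both sides by bounded sequences, we can assume that both pairs equal $(0,\xi_0)$. Then $g_k(X)=A_kXB_k$ and $\abs{A_ku}\abs{B_k^\T v}\asymp\abs{u}\abs{v}$. If we normalize $\abs{A_k}=1$, then $A_k^{\pm1}$ and $B_k^{\pm1}$ are bounded.
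\end{proof}

\subsection{The metric and the volume}\label{subsec:metric} Unless stated otherwise, $\Omega$ is a bounded domain in $M_{q,p}(\Rb)$ containing $0$, and $F=F_\Omega$.

Along a rank one line, $F$ is the Hilbert metric of an interval. So the formulas for $F$ and $\Vol$ hold in any chart containing $\Omega$, with the convention $1/\infty=0$. The function $F$ is upper semicontinuous, and hence so is $X\mapsto\Leb(W_X)$. Since $\Omega$ is bounded, there is a $c_0>0$ with
\begin{align}\label{eq:Fbounds}
c_0\abs{\nu}\le F(X;\nu)\le \frac{2\abs{\nu}}{\dist(X,\partial\Omega)}.
\end{align}
Thus $W_X$ is a symmetric convex body which \emph{contains the ball of radius $c_0$, for every $X\in\Omega$}.

Also by~\eqref{eq:Fbounds}, $K_\Omega$ is a length metric which is locally bi-Lipschitz to the Euclidean metric. If it is complete, then its closed balls are compact by the Hopf--Rinow theorem~\cite[I.3.7]{BH}.

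\begin{lemma}\label{lem:complete}
The metric $K_\Omega$ is complete if $\Omega$ is convex, if $\Omega$ is dually convex, or if $\Aut(\Omega)$ acts cocompactly.
\end{lemma}

\begin{proof}
A locally compact metric space with cocompact isometry group is complete, which settles the last case.

In the other two cases, each $y\in\partial\Omega$ is a zero of a polynomial $\lambda$ which is positive on $\Omega$ and affine along rank one lines. We can take $\lambda$ to be affine in the first case and of the form $\Delta(\cdot,Y)$ in the second. Positivity on $(-s_-,s_+)$ gives
\begin{align}\label{eq:logder}
-1/s_+\le d\log\lambda(\nu)\le 1/s_-.
\end{align}
So $\log\lambda$ is $1$-Lipschitz for $K_\Omega$. A $K_\Omega$-Cauchy sequence converges in $\overline\Omega$ by~\eqref{eq:Fbounds}, and we have just shown that its limit cannot be $y$.
\end{proof}

\part{Volume and recurrence}

\section{The dual domain}

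For a set $S$ of $p$-planes, let $S^*$ be the open set of $q$-planes transverse to every point of $\overline S$. We use the same notation with $p$ and $q$ exchanged. The set $\Omega^*$ need not be connected.

\begin{lemma}\label{lem:dual}\
\begin{enumerate}
\item $\Omega^*=\{Y:\Delta(\cdot,Y)>0\text{ on }\overline\Omega\}$, and this is a bounded neighborhood of $0$.
\item If $X\in\Omega$ and $Y\in\overline{\Omega^*}$, then $\Delta(X,Y)>0$ and $Y_X\in W_X$.
\item $\Omega^{**}$ is a bounded open subset of $M_{q,p}(\Rb)$ containing $\Omega$.
\item If $L\subset\Omega$ is compact, then $\{g\in\Aut(\Omega):gL\cap L\neq\emptyset\}$ is relatively compact in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula in (1) holds because $\overline\Omega$ is connected and $\Delta(0,Y)=1$. The set $\Omega^*$ contains a ball about $0$ because $\Omega$ is bounded. It is bounded because $\Omega$ contains a ball about $0$ and $\Delta(s\nu,Y)=1-s\ip{Y,\nu}$.

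For (2), note that $\Delta(\cdot,Y)\ge0$ on $\Omega$, and that this function is affine in each matrix entry. If it vanished at a point of $\Omega$, then by changing one entry at a time we would see that it vanishes near that point, and hence everywhere. This contradicts $\Delta(0,Y)=1$. Now~\eqref{eq:logder} gives $Y_X\in W_X$.

Part (2) shows that $\Omega\subset\Omega^{**}$, and $\Omega^{**}$ is bounded because $\Omega^*$ contains a ball about $0$. This proves (3).

For (4), suppose $x_k,g_kx_k\in L$. The pairs $(x_k,\xi_0)$ and $(g_kx_k,g_k\xi_0)$ lie in $L\times\overline{\Omega^*}$, which is a compact set of transverse pairs. By~\eqref{eq:Fbounds} and the invariance of $F$, Lemma~\ref{lem:compact} applies.
\end{proof}

\begin{definition}
Let $\wh\Omega$ be the connected component of $\Omega^{**}$ containing $\Omega$. It is a bounded domain preserved by $\Aut(\Omega)$. We say that $\Omega$ is \emph{reflexive} if $\Omega=\wh\Omega$.
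\end{definition}

If $\Omega$ is reflexive, then every $y\in\partial\Omega$ fails to be transverse to some element of $\overline{\Omega^*}$. So $\Omega$ is dually convex and $K_\Omega$ is complete.

\subsection{Small volume growth implies reflexivity}

\begin{proposition}\label{prop:reflexive}
If $K_\Omega$ is complete and a discrete group $\Gamma\le\Aut(\Omega)$ satisfies~\eqref{eq:growth}, then $\Omega$ is reflexive.
\end{proposition}

\begin{proof}
Suppose not. Then $\partial\Omega$ meets $\wh\Omega$. Let $U$ be an open coordinate box about a point of $\partial\Omega\cap\wh\Omega$, with $\overline U\subset\wh\Omega$. By Lemma~\ref{lem:dual}(4) applied to $\wh\Omega$, only finitely many $\gamma\in\Gamma$, say $m$, satisfy $\gamma U\cap U\ne\emptyset$. Let $\psi$ be the $K_\Omega$-distance to the base point. Then
\begin{align}\label{eq:mult}
\Vol\big(U\cap\Omega\cap\{\psi\le r\}\big)\le m\,V_\Gamma(r).
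\end{align}

Move from a point of $U\cap\Omega$ to the center of $U$, one coordinate at a time. This produces $X_0\in U\cap\Omega$, a unit coordinate direction $\nu$, and $s_0>0$ with $X_0+s_0\nu\in U\cap\partial\Omega$. Fix $\epsilon>0$ so that $X_0+(s_0+\epsilon)\nu\in U$.

We claim that for every $X$ near $X_0$, the segment $X+[0,s_0+\epsilon]\nu$ leaves $\Omega$. Otherwise there are $X_k\to X_0$ for which it does not, and then $K_\Omega(X_k,X_k+s_0\nu)$ is bounded. Since closed balls are compact, this gives $X_0+s_0\nu\in\Omega$, a contradiction.

Along each of these segments, $\psi$ starts below a fixed constant $r_0$ and tends to infinity at the first exit point. The function $\psi$ is locally Lipschitz, and $d\psi\in W_X$ wherever it is differentiable. Since $W_X$ contains the ball of radius $c_0$, inequality~\eqref{eq:cone} gives $\Leb(W_X)\ge c\abs{d\psi(\nu)}$ almost everywhere, with $c>0$ fixed. By Fubini's theorem, the left side of~\eqref{eq:mult} is at least $c'(r-r_0)$ for some $c'>0$. This contradicts~\eqref{eq:growth}.
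\end{proof}

\subsection{The geometry near the boundary}

\begin{lemma}\label{lem:exit}
Let $R$ and $\nu$ have rank one.
\begin{enumerate}
\item If $Y\in\Omega^*$, then $\{s\ge0:Y+sR\in\Omega^*\}=[0,s^*)$, where
\begin{align*}
1/s^*=\max\{\ip{R,X_Y}:X\in\overline\Omega\}.
\end{align*}
\item If $\Omega$ is reflexive and $X\in\Omega$, then $\{s\ge0:X+s\nu\in\Omega\}=[0,s_+)$, where
\begin{align*}
1/s_+=\max\{\ip{Y_X,\nu}:Y\in\overline{\Omega^*}\}.
\end{align*}
\end{enumerate}
In particular, every rank one line meets $\Omega^*$ in a connected set, and the same is true of $\Omega$ when it is reflexive.
\end{lemma}

\begin{proof}
Part (1) follows from~\eqref{eq:affine} and Lemma~\ref{lem:dual}(1).

For (2), if $X+s\nu\in\Omega$ then $\Delta(X+s\nu,\cdot)>0$ on $\overline{\Omega^*}$. Conversely, if this inequality holds, then by~\eqref{eq:affine} the segment from $X$ to $X+s\nu$ lies in $\Omega^{**}$, and hence in $\Omega$. Now apply~\eqref{eq:affine} once more.

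In both parts the maximum is positive because the sets are bounded.
\end{proof}

\begin{definition}
Let $U$ be either $\Omega$ or $\Omega^*$.
\begin{enumerate}
\item A \emph{ray} in $U$ is a half-open rank one segment in $U$ whose missing endpoint lies in $\partial U$. Such endpoints are called \emph{visible}.
\item A visible point $y$ is \emph{regular} if there is a smooth function $f$ near $y$, with $f(y)=0$ and $df_y\ne0$, which has the following property. For every $\epsilon>0$ and all $z$ close enough to $y$,
\begin{align*}
f(z)>\epsilon\abs{z-y}^2\ \Rightarrow\ z\in U,\qquad f(z)<-\epsilon\abs{z-y}^2\ \Rightarrow\ z\notin U.
\end{align*}
\item A ray in $\Omega$ is \emph{recurrent} for a group $H\le\Aut(\Omega)$ if there are points $x_k$ on it converging to its endpoint, and $h_k\in H$, so that $\{h_kx_k\}$ is relatively compact in $\Omega$.
\end{enumerate}
\end{definition}

These notions are invariant under projective transformations.

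\begin{lemma}\label{lem:regular}
Let $U=\Omega^*$, or let $U=\Omega$ and assume that $\Omega$ is reflexive.
\begin{enumerate}
\item Near a visible point, $U$ is the region on one side of a Lipschitz graph, and all points of this graph are visible.
\item With respect to $dA$, almost every visible point is regular.
\item At a regular point $y$, the covector $df_y$ has rank one, and it is non-zero on the direction of any ray ending at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $U=\Omega$, the other case being identical. Suppose $y$ is the endpoint of the ray from $X_0$ in the direction $\nu$. Let $X$ vary near $X_0$ in a hyperplane transverse to $\nu$. By Lemma~\ref{lem:exit}, near $y$ the domain is $\{X+s\nu:s<s_+(X)\}$. Moreover $1/s_+$ is the maximum of a family of functions which is bounded in $C^2$, so it is positive and semiconvex. This gives (1), and Alexandrov's theorem gives (2).

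For (3), let $Y$ attain the maximum at $X_0$. Then $\lambda=\Delta(\cdot,Y)$ is positive on $\Omega$, $\lambda(y)=0$, and $d\lambda_y(\nu)\ne0$. Hence $df_y$ is a non-zero multiple of $d\lambda_y=-\adj(I-Yy)Y$. The adjugate of a singular matrix has rank at most one.
\end{proof}

\section{A flow along rank one lines}\label{sec:flow}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:recurrence}
Suppose $\Omega$ is a reflexive bounded domain and $\Gamma\le\Aut(\Omega)$ is a discrete group satisfying~\eqref{eq:growth}. Then some ray in $\Omega$ is recurrent for $\Gamma$ and ends at a regular point.
\end{theorem}

For the rest of the section $\Omega$ and $\Gamma$ satisfy these hypotheses. By Lemma~\ref{lem:exit}, $F$ is continuous.

\subsection{The flow and its invariant measure}

Let $\Sigma$ be the set of regular points of $\partial\Omega^*$. It is $\Gamma$-invariant. By Lemma~\ref{lem:regular} it has positive $dA$-measure and lies in a countable union of Lipschitz graphs.

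For $Y\in\Sigma$, let $\nu(Y)\in M_{q,p}(\Rb)$ be the outward unit conormal of $\Omega^*$. It has rank one. For $(X,Y)\in\Omega\times\Sigma$ define the rank one vector
\begin{align*}
\nu(X,Y)=(I-XY)\,\nu(Y)\,(I-YX)\in T_X\Omega.
\end{align*}
Let $\phi_t$ be the flow on $\Omega\times\Sigma$ which fixes $Y$ and moves $X$ along the vector field $\nu(X,Y)/F(X;\nu(X,Y))$. Finally define the measure
\begin{align*}
d\mu=F\big(X;\nu(X,Y)\big)\,\Delta(X,Y)^{-n}\,dX\,dA(Y).
\end{align*}
It has the same null sets as $dX\,dA(Y)$.

\begin{lemma}\label{lem:flow}
The flow $\phi_t$ is defined for all $t$, and it moves $X$ along a rank one line at unit $F$-speed. It preserves $\mu$ and commutes with $\Gamma$. The group $\Gamma$ also preserves $\mu$.
\end{lemma}

\begin{proof}
We compute $\mu$ in two ways.

First fix $Y$ and use the coordinate $X'=X_Y$ on $\Omega$. By~\eqref{eq:differentials}, the vector field $\nu(\cdot,Y)$ becomes the constant field $\nu(Y)$, and
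\begin{align}\label{eq:mu1}
d\mu=F\big(X';\nu(Y)\big)\,dX'\,dA(Y).
\end{align}
So the orbits are the intersections of $\Omega$ with a family of parallel rank one lines. On each of them the flow is translation for the Hilbert metric, which is complete, and $F\,ds$ is the Hilbert length. By Fubini's theorem $\mu$ is flow-invariant.

Next fix $X$ and use the coordinate $\eta=Y_X\in T_X^*\Omega$. Let $\Omega^*_X$ and $\Sigma_X$ be the images of $\Omega^*$ and $\Sigma$. By~\eqref{eq:differentials}, $\nu(X,Y)$ is the image of $\nu(Y)$ under the inverse transpose of the differential of $Y\mapsto Y_X$. So it is an outward conormal of $\Omega^*_X$. Let $\nb(\eta)$ be the outward unit conormal. The change of variables formula for surface measure gives
\begin{align}\label{eq:mu2}
d\mu=F\big(X;\nb(\eta)\big)\,dA(\eta)\,dX,\qquad \eta\in\Sigma_X.
\end{align}

For $\gamma\in\Gamma$, the ratio $\Delta(\gamma X,\gamma Y)/\Delta(X,Y)$ is a function of $X$ times a function of $Y$. This is because $\Delta$ is the determinant of a matrix whose columns are bases of the two planes. Since $Y_X=-d_X\log\Delta$, it follows that $\gamma$ maps $\Omega_X^*$ to $\Omega^*_{\gamma X}$ by the cotangent map $(d\gamma_X^*)^{-1}$ followed by a translation. Therefore $\nb\,dA$ is sent to $\abs{\det d\gamma_X}^{-1}d\gamma_X(\nb)\,dA$, while $dX$ is multiplied by $\abs{\det d\gamma_X}$. As $F$ is $\Gamma$-invariant, so are the vector field and the measure~\eqref{eq:mu2}.
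\end{proof}

\subsection{Bounding the measure}

By definition, the covectors in $W_X$ are bounded by $F$ on rank one vectors. We single out the vectors on which this bound is nearly attained by a covector \emph{of rank one}.

\begin{definition}
Let $C\ge1$. A rank one vector $\nu$ at $X\in\Omega$ is \emph{$C$-good} if there is a rank one $R\in C\cdot W_X$ with $\abs{\ip{R,\nu}}\ge F(X;\nu)$. Let $\Gc_C\subset\Omega\times\Sigma$ be the set of pairs $(X,Y)$ for which $\nu(X,Y)$ is $C$-good.
\end{definition}

Being $C$-good is a closed condition. It is invariant under $\Aut(\Omega)$ and under rescaling $\nu$.

\begin{lemma}\label{lem:mass}
For each $C$ there is a constant $C'$ so that, for every Borel set $S\subset\Omega$,
\begin{align*}
\mu\big(\Gc_C\cap(S\times\Sigma)\big)\le C'\Vol(S).
\end{align*}
\end{lemma}

\begin{proof}
Fix $X$ and write $W=W_X$. By~\eqref{eq:mu2} it is enough to bound the integral of $F(X;\nb)$ over the $C$-good part of $\Sigma_X$ by $C'\Leb(W)$.

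Suppose $R\in CW$ has rank one. By Lemma~\ref{lem:exit}, each line parallel to $R$ meets $\Omega_X^*$ in an interval. A point of $\Sigma_X$ on this line with $\ip{R,\nb}\ne0$ is an endpoint of the interval, so there are at most two such points. By Lemma~\ref{lem:dual}(2) we have $\Sigma_X\subset W$. So the area formula and~\eqref{eq:cone} give
\begin{align}\label{eq:crofton}
\int_{\Sigma_X}\abs{\ip{R,\nb}}\,dA\le 2\abs{R}\Leb_{d-1}(\pi_RW)\le Cd\,\Leb(W).
\end{align}

Now choose a maximal family $R_1,\dots,R_m$ of rank one elements of $CW$ with $R_i-R_j\notin\frac12W$ for $i\neq j$. The sets $R_i+\frac14W$ are disjoint and lie in $(C+\frac14)W$, so $m\le(4C+1)^d$. If $\nb$ is $C$-good and $R$ is as in the definition, then $R-R_i\in\frac12W$ for some $i$. Hence $F(X;\nb)\le2\abs{\ip{R_i,\nb}}$. Summing~\eqref{eq:crofton} over the $R_i$ proves the lemma with $C'=2Cd(4C+1)^d$.
\end{proof}

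\begin{lemma}\label{lem:good}
For each compact set $L\subset\Omega$ there is a $C$ with the following property. If $X\in L$, $\nu$ has rank one, and $X+s\nu\in\Omega$, then $\nu$ is $C$-good at $X+s\nu$.
\end{lemma}

\begin{proof}
We can assume that $\abs{\nu}=1$ and $0\le s<s_+$, where $s_\pm$ are computed at $X$. By Lemma~\ref{lem:exit} there is a $Y\in\overline{\Omega^*}$ with $\ip{Y_X,\nu}=1/s_+$. Since $Y_X\nu$ has rank one and trace $1/s_+$,
\begin{align*}
Y_{X+s\nu}=(I-sY_X\nu)^{-1}Y_X=Y_X+\frac{s\,s_+}{s_+-s}\,Y_X\nu Y_X.
\end{align*}
Define
\begin{align*}
R=\frac{s_+^2}{s_+-s}\,Y_X\nu Y_X=Y_{X+s\nu}+\big(s_+Y_X\nu Y_X-Y_X\big).
\end{align*}
By the first expression, $R$ has rank one and $\ip{R,\nu}=1/(s_+-s)$.

In the second expression, $Y_{X+s\nu}$ lies in $W_{X+s\nu}$ by Lemma~\ref{lem:dual}(2). The term in parentheses is bounded in terms of $L$ only, because $L\times\overline{\Omega^*}$ is compact. Since $W_{X+s\nu}$ contains the ball of radius $c_0$, we get $R\in C_1W_{X+s\nu}$ with $C_1$ depending only on $L$. Finally,
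\begin{align*}
F(X+s\nu;\nu)=\frac1{s_+-s}+\frac{1}{s_-+s}\le\Big(1+\frac{s_+}{s_-}\Big)\ip{R,\nu},
\end{align*}
and $s_+/s_-$ is bounded in terms of $L$.
\end{proof}

\subsection{Recurrence}

\begin{lemma}\label{lem:recurrent}
For $\mu$-almost every $(X,Y)$, the two rays from $X$ in the directions $\pm\nu(X,Y)$ are both recurrent for $\Gamma$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts properly on $\Omega$, and freely outside a null set. Let $\Dc\subset\Omega$ be a Borel fundamental set. For a measurable $\Gamma$-invariant set $Z\subset\Omega\times\Sigma$, put $\bar\mu(Z)=\mu(Z\cap(\Dc\times\Sigma))$. This number is unchanged if $\Dc\times\Sigma$ is replaced by another fundamental set, such as its image under $\phi_t$. So $\bar\mu$ is flow-invariant.

Let $B(r)$ be the closed ball of radius $r$ about the base point. It is compact. Fix $r_0$, let $Z=(\Gamma B(r_0))\times\Sigma$, and let
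\begin{align*}
Z_0=\{z\in Z:\phi_j(z)\notin Z\text{ for all integers }j\ge1\}.
\end{align*}
The sets $\phi_j(Z_0)$ with $j\ge0$ are pairwise disjoint. By Lemma~\ref{lem:good} they all lie in one set $\Gc_C$, and $\phi_j(Z_0)$ lies over $\Gamma B(r_0+j)$. So Lemma~\ref{lem:mass} gives
\begin{align*}
(m+1)\,\bar\mu(Z_0)=\bar\mu\Big(\bigcup_{j=0}^m\phi_j(Z_0)\Big)\le C'\,V_\Gamma(r_0+m)
\end{align*}
for all $m\ge0$. By~\eqref{eq:growth}, $Z_0$ is a null set.

A point of $Z$ which returns to $Z$ at only finitely many positive integer times lies in $\bigcup_{j\ge0}\phi_{-j}(Z_0)$. So almost every point of $Z$ returns infinitely often. The same argument applies to the reversed flow. Now let $r_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recurrence}]
By Fubini's theorem we can fix $Y\in\Sigma$ so that the conclusion of Lemma~\ref{lem:recurrent} holds for almost every $X\in\Omega$. In the coordinate $X'=X_Y$, the rays in that lemma are all parallel to $\nu(Y)$.

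By Lemma~\ref{lem:regular}, the visible points of $\partial\Omega$ in this chart which are not regular form a $dA$-null set. So almost every line parallel to $\nu(Y)$ avoids them. Choose such a line through a point at which both rays are recurrent. These two rays have distinct endpoints, because $\Omega$ is bounded in the original chart. At most one of the endpoints is at infinity in the coordinate $X'$, and so at least one is regular.
\end{proof}

\part{The domain is symmetric}

\section{Rescaling at a regular point}

In this section we prove the following theorem, in which there is no hypothesis on volume.

\begin{theorem}\label{thm:rescaling}
Suppose $p,q>1$ and $\Omega\subset\Gr_p(\Rb^{p+q})$ is a reflexive bounded domain. If some ray in $\Omega$ is recurrent for $\Aut(\Omega)$ and ends at a regular point, then $\Omega$ is projectively isomorphic to $\Bc_{p,q}$.
\end{theorem}

Write matrices in block form as
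\begin{align*}
X=(t,a,b,Z)=\begin{pmatrix}t&a^\T\\ b&Z\end{pmatrix},\qquad t\in\Rb,\quad a\in\Rb^{p-1},\quad b\in\Rb^{q-1},
\end{align*}
and let $E=e_1\otimes e_1=(1,0,0,0)$.

By Lemma~\ref{lem:regular}(3), after a transformation of the form $X\mapsto AXB+C$ we can assume the following: the ray ends at $0$, it consists of positive multiples of $E$, and the function $f$ in the definition of a regular point has $df_0=dt$. Now $0\notin\Omega$, but $\Omega$ is still bounded in the chart, so $\xi_0\in\Omega^*$. Let $H(a,b)$ be the quadratic form with
\begin{align*}
f(0,a,b,0)=-H(a,b)+o(\abs a^2+\abs b^2),
\end{align*}
and let
\begin{align*}
T=\{(t,a,b,0):t>H(a,b)\}.
\end{align*}

By recurrence there are $\tau_k\to0$ and $\gamma_k\in\Aut(\Omega)$ so that the points $\gamma_k(\tau_k^2E)$ stay in a compact set $L\subset\Omega$. Define
\begin{align*}
\delta_k(t,a,b,Z)=(\tau_k^2t,\tau_ka,\tau_kb,Z),\qquad g_k=\gamma_k\delta_k.
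\end{align*}
The map $\delta_k$ multiplies the first row and the first column by $\tau_k$. So it belongs to $G$ and fixes $\xi_0$. On the slice $\{Z=0\}$ we have $\tau_k^{-2}f\circ\delta_k\to t-H(a,b)$ locally uniformly. Hence, for $X=(t,a,b,0)$ and $k$ large,
\begin{align}\label{eq:slice}
\delta_kX\in\Omega\ \text{ if }\ t>H(a,b),\qquad \delta_kX\notin\Omega\ \text{ if }\ t<H(a,b).
\end{align}
The first statement holds uniformly on compact subsets of $T$.

\subsection{The rescaling maps converge}

\begin{lemma}\label{lem:frames}
The sequence $g_k$ is relatively compact in $G$.
\end{lemma}

\begin{proof}
For $\nu$ of rank one, set
\begin{align*}
F_k(\nu)=F(\tau_k^2E;\delta_k\nu)=F\big(g_kE;dg_k(\nu)\big).
\end{align*}
Below, $c$ and $C$ denote positive constants independent of $k$, and $k$ is large. For a vector $u$ we write $u=u_1e_1+u'$ with $u'\perp e_1$. We have four estimates.
\begin{enumerate}
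\item There are norms $\alpha_k$ on $\Rb^q$ and $\beta_k$ on $\Rb^p$ with $F_k(u\otimes v)\asymp\alpha_k(u)\beta_k(v)$. This holds because $F$ is comparable to the Euclidean norm on $L$, and $dg_k$ has the form $\nu\mapsto A\nu B$. We normalize $\alpha_k(e_1)=1$.
\item $F_k(u\otimes e_1)\le C\abs u$ and $F_k(e_1\otimes v)\le C\abs v$. This holds because, by~\eqref{eq:slice}, $\delta_k^{-1}\Omega$ contains a fixed neighborhood of $E$ in the slice $\{Z=0\}$.
\item $F_k(E)\ge1$, because $0\notin\Omega$.
\item $F_k(u\otimes v)\ge c_0\abs{u'}\abs{v'}$. This follows from~\eqref{eq:Fbounds}, because $\delta_k$ does not change the block $Z$.
\end{enumerate}

The first three estimates give $\beta_k(e_1)\asymp1$, $\alpha_k(u)\le C\abs u$, and $\beta_k(v)\le C\abs v$. Since $p>1$, we can take $v=e_2$ in (4). This gives $\alpha_k(u)\ge c\abs{u'}$. Then
\begin{align*}
\abs{u_1}=\alpha_k(u_1e_1)\le\alpha_k(u)+C\abs{u'}\le C\alpha_k(u),
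\end{align*}
and so $\alpha_k(u)\asymp\abs u$. Since $q>1$, the same argument gives $\beta_k(v)\asymp\abs v$.

Thus $\abs{dg_k(\nu)}\asymp F_k(\nu)\asymp\abs\nu$ for all rank one vectors $\nu$ at $E$. Also $(g_kE,g_k\xi_0)\in L\times\overline{\Omega^*}$. So Lemma~\ref{lem:compact} applies.
\end{proof}

Pass to a subsequence with $g_k\to g\in G$, and let $\Omega'=g^{-1}\Omega$. This is a reflexive bounded domain containing $E$. By~\eqref{eq:slice}, $T\subset\overline{\Omega'}$. Since $\Omega$ is open, \eqref{eq:slice} also shows that no point $(t,a,b,0)$ with $t<H(a,b)$ lies in $\Omega'$. Since $\Omega'$ is open, it follows that
\begin{align}\label{eq:limit}
T\subset\overline{\Omega'}\quad\text{ and }\quad(H(a,b),a,b,0)\in\partial\Omega'\ \text{ for all }a,b.
\end{align}

\subsection{Identifying the limit}

Write $2H(a,b)=a^\T Pa+2a^\T Mb+b^\T P'b$ with $P$ and $P'$ symmetric.

\begin{lemma}
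The matrices $P$ and $P'$ are positive definite.
\end{lemma}

\begin{proof}
Suppose $a\ne0$ and $H(a,0)\le0$. Then the rank one line $\{(1,sa,0,0):s\in\Rb\}$ lies in $T$, so the corresponding pencil lies in $\overline{\Omega'}$. But $\overline{\Omega'}$ is a compact subset of some affine chart, and such a set contains no pencil. The argument for $P'$ is the same.
\end{proof}

Write vectors in $\Rb^p\oplus\Rb^q$ as $w=(x_1,x',y_1,y')$. Let $\norm{z}^2=z^\T P^{-1}z$ for $z\in\Rb^{p-1}$, and define
\begin{align*}
Q(w)=2x_1y_1+\norm{x'+My'}^2-y'^{\,\T}P'y'.
\end{align*}
This quadratic form has signature $(p,q)$. Let $\Bc_Q$ be the set of $p$-planes on which it is positive definite. This set is connected and projectively isomorphic to $\Bc_{p,q}$. So the next lemma completes the proof of Theorem~\ref{thm:rescaling}.

\begin{lemma}
$\Omega'=\Bc_Q$.
\end{lemma}

\begin{proof}
The plane $(t,a,b,0)$ consists of the vectors $w=(x_1,x',tx_1+a^\T x',x_1b)$. On this plane
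\begin{align}\label{eq:Q}
Q(w)=2\big(t-H(a,b)\big)x_1^2+\norm{x'+x_1(Pa+Mb)}^2.
\end{align}
In particular $E\in\Bc_Q$.

Given $w=(1,x',y_1,y')$, let $X(w)=(t,a,b,0)$ where
\begin{align*}
b=y',\qquad a=-P^{-1}(x'+Mb),\qquad t=y_1-a^\T x'.
\end{align*}
Then $w\in X(w)$ and $Q(w)=2(t-H(a,b))$. So~\eqref{eq:limit} and~\eqref{eq:Q} give:
\begin{enumerate}
\item[(a)] if $Q(w)>0$, then $X(w)\in\overline{\Omega'}$;
\item[(b)] if $Q(w)=0$, then $X(w)\in\partial\Omega'$, and $Q>0$ on $X(w)\setminus\Rb w$.
\end{enumerate}

Let $\Lambda$ be the closure of $(\Omega')^*$. We first show that $\Bc_Q\subset\Omega'$. By (a), a plane $\xi\in(\Omega')^*$ contains no vector with $x_1\ne0$ and $Q>0$. So $Q\le0$ on $\xi$ whenever $\xi\not\subset\{x_1=0\}$. Such planes are dense in the open set $(\Omega')^*$, and hence $Q\le0$ on every plane in $\Lambda$. Therefore $\Bc_Q\subset(\Omega')^{**}$. Since $\Bc_Q$ is connected and contains $E$, reflexivity gives $\Bc_Q\subset\Omega'$.

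For the other inclusion, let $w$ be an isotropic vector with $x_1=1$. By (b) and reflexivity, $X(w)$ meets some $\xi\in\Lambda$ non-trivially. Since $Q\le0$ on $\xi$, (b) forces $w\in\xi$. The lines spanned by such vectors are dense among the isotropic lines, and $\Lambda$ is compact. So every isotropic line lies in a plane of $\Lambda$.

The planes of $\Omega'$ are transverse to those of $\Lambda$, so they contain no isotropic line. Thus $Q$ is definite on each plane of $\Omega'$. Since $\Omega'$ is connected and contains $E$, we conclude that $\Omega'\subset\Bc_Q$.
\end{proof}

\section{Finishing the proof of Theorem~\ref{thm:main}}

Suppose $\Omega$ and $\Gamma$ are as in Theorem~\ref{thm:main}. By Proposition~\ref{prop:reflexive}, $\Omega$ is reflexive. By Theorem~\ref{thm:recurrence}, it contains a recurrent ray ending at a regular point. By Theorem~\ref{thm:rescaling}, it is projectively isomorphic to $\Bc_{p,q}$. \qed

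\begin{proof}[Proof of Corollary~\ref{cor:main}]
The metric $K_\Omega$ is complete by Lemma~\ref{lem:complete}, and $V_\Gamma$ is bounded. So by Theorem~\ref{thm:main} we can assume that $\Omega=\Bc_{p,q}$. The group $\PO(p,q)$ acts transitively on this domain with compact stabilizers, and it preserves $\Vol$. So $\Vol$ is a constant multiple of the push-forward of Haar measure, and $\Gamma$ is a lattice.
\end{proof}

\section{An example with linear volume growth}\label{sec:example}

In this section $p=q=2$, and
\begin{align*}
\Omega=\{X\in M_{2,2}(\Rb):X_{ij}>0\text{ for all }i,j,\ \det X>0\}
\end{align*}
is the totally positive part of $\Gr_2(\Rb^4)$. Let $A\cong\Rb^3$ be the group of maps $X\mapsto D_1XD_2$, where $D_1$ and $D_2$ are positive diagonal matrices. It preserves $\Omega$.

\begin{proposition}
The set $\Omega$ is a bounded, dually convex domain which is not projectively isomorphic to $\Bc_{2,2}$. If $\Gamma$ is a lattice in $A$, then $V_\Gamma(r)=O(r)$.
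\end{proposition}

\begin{proof}
In the coordinates $\log X_{ij}$ the set $\Omega$ is a half-space, so it is connected. It is defined by the positivity of the six Pl\"ucker coordinates $1$, $X_{ij}$, and $\det X$. One of them vanishes at each boundary point in $\Gr_2(\Rb^4)$, so $\Omega$ is dually convex.

Choose $Y$ with negative entries and positive determinant. Then $\Delta(X,Y)=1-\tr(YX)+\det Y\det X$ is a positive combination of all six Pl\"ucker coordinates. So $Y$ is transverse to every point of $\overline\Omega$, and $\Omega$ is bounded in the corresponding chart.

The group $A$ is diagonal and $3$-dimensional, while $\PO(2,2)$ has real rank two. So $\Omega$ is not projectively isomorphic to $\Bc_{2,2}$.

The group $A$ acts simply transitively on each level set of the function
\begin{align*}
\omega(X)=\log\frac{\det X}{X_{12}X_{21}}.
\end{align*}
By~\eqref{eq:logder}, $\omega$ is Lipschitz for $K_\Omega$. So it is enough to show that the quotient of $\{\abs\omega\le r\}$ by $\Gamma$ has volume $O(r)$.

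If $\omega(X)\ge0$, then $X_{11}X_{22}\ge2X_{12}X_{21}$. So we can multiply any one entry of $X$ by a number in $(\frac12,2)$ without leaving $\Omega$. This gives $F(X;e_i\otimes e_j)\le3/X_{ij}$, and hence
\begin{align*}
d\Vol\le 6^4\prod_{i,j}d\log X_{ij}\quad\text{ on }\{\omega\ge0\}.
\end{align*}
In logarithmic coordinates $A$ acts by translations, and $\{0\le\omega\le r\}$ is a slab of width $O(r)$ bounded by two orbits of $A$. So its quotient by any lattice in $A$ has volume $O(r)$.

Finally, the involution $(x_1,x_2,y_1,y_2)\mapsto(-x_1,y_1,x_2,y_2)$ of $\Rb^4$ acts on the chart by
\begin{align*}
X\mapsto\frac1{X_{12}}\begin{pmatrix}X_{11}&1\\ \det X&X_{22}\end{pmatrix}.
\end{align*}
It preserves $\Omega$, normalizes $A$, and changes the sign of $\omega$. So the same bound holds for $\{-r\le\omega\le0\}$.
\end{proof}

\begin{thebibliography}{GKZ94}

\bibitem[Ben08]{B2008}
Y.~Benoist, \emph{A survey on divisible convex sets}, in Geometry, analysis and topology of discrete groups, Adv. Lect. Math. 6, Int. Press, 2008, 1--18.

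\bibitem[Ben60]{B1960}
J.-P.~Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France \textbf{88} (1960), 229--332.

\bibitem[BH99]{BH}
M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CG24]{CG}
A.~Chalumeau and B.~Galiay, \emph{Proper almost-homogeneous domains of the Einstein universe}, arXiv:2407.18577.

\bibitem[CLT15]{CLT2015}
D.~Cooper, D.~Long, and S.~Tillmann, \emph{On convex projective manifolds and cusps}, Adv. Math. \textbf{277} (2015), 181--251.

\bibitem[EG92]{EG}
L.~C.~Evans and R.~F.~Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem[Fai24]{F2024}
D.~Faifman, \emph{A Funk perspective on volume, billiards and Mahler's conjecture}, J. Differential Geom. \textbf{127} (2024).

\bibitem[Gal24]{G2024}
B.~Galiay, \emph{Rigidity of proper almost-homogeneous domains in positive flag manifolds}, arXiv:2407.18747.

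\bibitem[Gal26]{G2026}
B.~Galiay, \emph{Metric properties of domains in real-type Nagano spaces}, arXiv:2605.29320.

\bibitem[GKZ94]{GKZ}
I.~M.~Gelfand, M.~M.~Kapranov, and A.~V.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[Mar12]{M2012}
L.~Marquis, \emph{Exemples de vari\'et\'es projectives strictement convexes de volume fini en dimension quelconque}, Enseign. Math. \textbf{58} (2012), 3--47.

\bibitem[SM02]{SM2002}
\'E.~Soci\'e-M\'ethou, \emph{Caract\'erisation des ellipso\"ides par leurs groupes d'automorphismes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 537--548.

\bibitem[vLZ19]{vLZ}
W.~van Limbeek and A.~Zimmer, \emph{Rigidity of convex divisible domains in flag manifolds}, Geom. Topol. \textbf{23} (2019), 171--240; arXiv:1510.04118.

\bibitem[Zim18]{Z2018}
A.~Zimmer, \emph{Proper quasi-homogeneous domains in flag manifolds and geometric structures}, Ann. Inst. Fourier \textbf{68} (2018), 2635--2662.

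\end{thebibliography}

\end{document}
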